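\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\halmos}{\rule{1ex}{1.4ex}}
\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\mbox{$\halmos$}\vspace{1em}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\coev}{\operatorname{coev}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ep}{\epsilon}

\title{{\bf Graded vertex algebras, conformal vectors and the Verlinde
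conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple $\Z$-graded vertex algebra such that (i) its
$\N$-graded modules are completely reducible and (ii)
$0<\dim V/C_{2}(V)<\infty$. We assume no conformal vector, no action of
$\mathfrak{sl}_{2}$, no restriction on the weights and no self-duality.
We prove that $V$ has a conformal vector whose operator $L(0)$ is the
given grading, that the Verlinde conjecture holds for $V$, and that the
braided tensor category of $V$-modules is rigid and nondegenerate. We
also prove that $V$ has a conformal vector for which it is
$\frac{1}{2}\N$-graded and self-contragredient, with one-dimensional
weight zero subspace. This last statement holds for every simple
$C_{2}$-cofinite vertex operator algebra, rational or not. An example
shows that without (i) there may be no conformal vector at all.
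\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The Verlinde conjecture \cite{V} asserts that the fusion rules of a
rational conformal field theory become diagonal after the modular
transformation $\tau\mapsto -1/\tau$. Moore and Seiberg \cite{MS}
explained it by carrying a field around the two cycles of a torus. Huang
\cite{H0}, \cite{H2} proved it for simple vertex operator algebras $V$
under three hypotheses. The first concerns the conformal structure: there
are no negative weights, $V_{(0)}=\C\one$ and $V'\cong V$. The second is
complete reducibility and the third is $C_{2}$-cofiniteness. He deduced
that the $V$-modules form a modular tensor category \cite{H0}, \cite{H3}.

The second and third hypotheses have received much attention. McRae
\cite{M1}, \cite{M2}, using ideas of Etingof and Penneys \cite{EP},
obtained a possibly nonsemisimple modular tensor category without
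complete reducibility, for $\N$-graded self-contragredient $V$. Dong,
Gao, Ren and Zhu \cite{DGRZ} showed that the third hypothesis can be
replaced by finite strong generation. There are also rigidity theorems
under weaker forms of the first hypothesis; see \cite{WY}, where $V'$ is
assumed to be invertible, and \cite{ZR}. In all of these results the
Virasoro element is part of the data.

Here we delete the first hypothesis, and the Virasoro element with it.
The other two hypotheses make sense for any $\Z$-graded vertex algebra.
We show that they produce a conformal vector (Theorems \ref{inner} and
\ref{regrade}) and that they imply the Verlinde conjecture, rigidity and
nondegeneracy (Theorems \ref{main} and \ref{modular}). Theorem
\ref{regrade} also says that the grading of any simple $C_{2}$-cofinite
vertex operator algebra is a shift, in the sense of Dong and Mason
\cite{DM}, of a self-contragredient $\frac12\N$-grading with
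one-dimensional weight zero subspace.

The conformal vector comes from the algebraic independence of the
Eisenstein series of weights $4$ and $6$. Because of it, the $q$-traces
control the genus-one coinvariants over the whole plane of Weierstrass
equations. Hence modules can be deformed when the circumference of the
cylinder is changed, and the conformal vector is a second derivative of
this deformation. To change the grading, we use the filtrations that
Dong, Gao, Ren and Zhu attach to a character of $V/C_{2}(V)$. These
filtrations, Lemmas \ref{degree} and \ref{radical}, and the plan of
correcting the conformal vector by a derivative are due to them
\cite{DGRZ}. Their setting is that of vertex operator algebras with no
negative weights and $V_{(0)}=\C\one$, so we include proofs. We remove
the obstruction to the correction by a different, algebraic argument. The
last step follows the method of Moore-Seiberg and Huang.

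We do not remove $C_{2}$-cofiniteness, and we do not know whether the
grading can be dispensed with.

Section 1 collects facts on spanning sets and $q$-traces. The conformal
vectors are constructed in Section 2. Section 3 contains the proofs of
rigidity and of the Verlinde conjecture, and Section 4 that of
nondegeneracy.

\section{Graded vertex algebras, modules and $q$-traces}

Our references for vertex algebras are \cite{FHL} and \cite{LL}. We write
$Y(u,z)=\sum_{n}u_{n}z^{-n-1}$ and $Tu=u_{-2}\one$. A {\it graded vertex
algebra} is a vertex algebra $V=\coprod_{n\in\Z}V_{(n)}$ over $\C$ with
$\one\in V_{(0)}$ and $\wt u_{n}v=\wt u+\wt v-n-1$. Let $\dd$ be the
grading operator. A {\it graded module} is a module for the vertex algebra
$V$ with a grading $M=\coprod_{n}M(n)$ in which $u_{n}$ has degree
$\wt u-n-1$. For $n\ge 2$, $C_{n}(M)$ is the span of the vectors
$u_{-n}w$. We shall consider the following conditions:

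\begin{enumerate}
\item[(R)] Every $\N$-graded $V$-module is a direct sum of irreducible
graded modules.
\item[(C)] $0<\dim V/C_{2}(V)<\infty$.
\end{enumerate}

The inequality $V\ne C_{2}(V)$ is automatic if the weights are bounded
below \cite{L2}. Thus for a vertex operator algebra, (R) and (C) are the
second and third hypotheses of \cite{H0}. From now on {\it $V$ is a simple
graded vertex algebra satisfying (C)}. We fix a graded complement $U$ of
$C_{2}(V)$.

The next two lemmas are versions of results in \cite{GN}, \cite{L2} and
\cite{Bu}. They hold, with the same proofs, for gradings by $\frac12\Z$.

\begin{lemma}\label{span}
The space $V$ is spanned by the vectors
\begin{equation}\label{mono}
u^{1}_{-1-k_{1}}\cdots u^{r}_{-1-k_{r}}\one,\qquad
u^{i}\in U \mbox{ homogeneous},\quad k_{1}>\cdots>k_{r}\ge 0.
\end{equation}
The weight of (\ref{mono}) differs from $d=\sum k_{i}$ by at most
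$C(\sqrt{2d}+1)$, where $C$ depends only on $U$. In particular,
$\coprod_{n\le N}V_{(n)}$ is finite dimensional for every $N$.
\end{lemma}
\pf
Let $F^{d}$ be the span of all
$u^{1}_{-1-k_{1}}\cdots u^{r}_{-1-k_{r}}\one$ with $u^{i}\in V$,
$k_{i}\ge 0$ and $\sum k_{i}\ge d$. By \cite{L2}, for any vertex algebra
we have $F^{1}=C_{2}(V)$, $u_{n}F^{d}\subset F^{d-n-1}$ and
$TF^{d}\subset F^{d+1}$, and $\coprod F^{d}/F^{d+1}$ is a commutative
algebra with derivation $T$, generated as a differential algebra by
$V/C_{2}(V)$. The Leibniz formula for $T^{2k}(uv)$ expresses a monomial
$\prod T^{k_{i}}u^{i}$ with a repeated exponent $k>0$ through monomials
with larger $\sum k_{i}^{2}$. Factors with exponent $0$ can be multiplied
together. So the vectors (\ref{mono}) span $\coprod F^{d}/F^{d+1}$.

The estimate follows from $r(r-1)/2\le d$. It shows that only finitely
many $F^{d}/F^{d+1}$ contain a given weight. Finally $\bigcap F^{d}$ is
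a proper ideal, hence zero.
\epfv

\begin{lemma}\label{cyclic}
Let $M$ be a $\Z$-graded module generated by a homogeneous vector $w$. Then
$\coprod_{n\le N}M(n)$ is finite dimensional for all $N$, and
$M/C_{n}(M)$ is finite dimensional for all $n\ge 2$.
\end{lemma}
\pf
The module $M$ is spanned by the vectors $v_{k}w$ (see \cite{LL}). Choose
$l\ge 0$ with $u_{k}w=0$ for $u\in U$ and $k\ge l$. For $u\in U$, the
Jacobi identity gives
\[
\sum_{j\ge 0}\binom{l}{j}(u_{-m+j}v)_{k+l-j}w
=\sum_{j\ge 0}(-1)^{j}\binom{-m}{j}u_{l-m-j}v_{k+j}w.
\]
We may take $n$ so large that $u_{-n}$ has positive degree for all
homogeneous $u\in U$. All but finitely many of the vectors (\ref{mono}),
formed from a basis of $U$, have the form $u_{-m}v$ with $m\ge l+n$. Let
$B$ be the set of the remaining ones. By induction on the weight, $M$ is
spanned by the vectors $u^{1}_{-n_{1}}\cdots u^{r}_{-n_{r}}v_{k}w$ with
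$u^{i}\in U$, $n_{i}\ge n$, $v\in B$ and $k\in\Z$. Both assertions follow.
\epfv

Following Zhu \cite{Z}, put $o(u)=u_{\wt u-1}$ for homogeneous $u$, and
\[
Y[u,y]=Y(e^{y\dd}u,e^{y}-1).
\]
Then $(V,Y[\cdot,y],\one)$ is a vertex algebra with translation operator
$T+\dd$. Let $f(y)=e^{y}/(e^{y}-1)^{2}$. Zhu's algebra $A(V)$ is the
quotient of $V$ by the span of the vectors $\res_{y}f(y)Y[u,y]v$, and its
commutators are the classes of the vectors $\res_{y}Y[u,y]v$. Every
$A(V)$-module is the degree zero part of an $\N$-graded module, and the
irreducible $A(V)$-modules correspond to the irreducible $\N$-graded
modules $M$ with $M(0)\ne 0$. None of this needs a conformal vector; see
\cite{DK}.

Let $\wp(y)=y^{-2}+\cdots\in\C[g_{2},g_{3}]((y))$ be the Weierstrass
series. For the lattice $2\pi i(\Z+\Z\tau)$, the coefficients $g_{2}$ and
$g_{3}$ become power series in $q=e^{2\pi i\tau}$. These two series are
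algebraically independent, and $\wp=f+\frac{1}{12}$ at $q=0$. If $M$ is
$\N$-graded with $\dim M(n)<\infty$, then the $q$-trace
$u\mapsto\sum_{n}q^{n}\tr_{M(n)}o(u)$ vanishes on the vectors
\begin{equation}\label{ward}
\res_{y}Y[u,y]v,\qquad \res_{y}\wp(y)Y[u,y]v\qquad (u,v\in V).
\end{equation}
These are Zhu's identities (\cite{Z}, Section 4.3). Their proof uses only
the Jacobi identity, the grading and the cyclicity of the trace.

\section{The existence of conformal vectors}

Let $\Bbbk=\C[\ep]/(\ep^{2})$ and $\lambda=1+\ep$.

\begin{prop}\label{lift}
Assume (R), and let $M$ be an irreducible $\N$-graded module with
$M(0)\ne 0$. There is a linear map $\phi:V\to\Bbbk$, congruent to
$\tr_{M(0)}o(\cdot)$ modulo $\ep$, such that
$\phi(\res_{y}f(\lambda y)Y[u,y]v)=0$ for all $u,v\in V$.
\end{prop}
\pf
Let $\mathcal{M}$ be the quotient of the $\C[g_{2},g_{3}]$-module
$V[g_{2},g_{3}]$ by the submodule generated by the vectors (\ref{ward}).
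The second of these is $u_{-2}v$ plus terms involving only vectors of
lower weight. So $\mathcal{M}$ is generated by $U$. In the same way
$A(V)$ is finite dimensional, and by (R) it is semisimple. Let $r$ be the
number of its irreducible modules. The fiber of $\mathcal{M}$ at the point
$P=(g_{2}^{0},g_{3}^{0})$ given by $q=0$ is $A(V)/[A(V),A(V)]$, which has
dimension $r$.

By Lemma \ref{cyclic}, the $r$ irreducible $\N$-graded modules have
$q$-traces. These are linear functionals on
$\mathcal{M}\otimes_{\C[g_{2},g_{3}]}\C((q))$. They are independent over
$\C((q))$, because their constant terms are independent over $\C$. Since
$\C[g_{2},g_{3}]\to\C((q))$ is injective, the generic rank of $\mathcal{M}$
is at least $r$. By Nakayama's lemma, the localization of $\mathcal{M}$ at
$P$ is free of rank $r$.

Hence a functional on the fiber at $P$ lifts to any $\Bbbk$-valued point
over $P$. We take the point $(\lambda^{4}g_{2}^{0},\lambda^{6}g_{3}^{0})$,
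at which $\wp(y)=\lambda^{2}(f(\lambda y)+\frac{1}{12})$.
\epfv

By a {\it $\lambda$-module} we mean a $\Z$-graded $\Bbbk$-module $N$ with
operators $u\langle n\rangle$ of degree $-n$, linear in $u\in V$, having
the following properties. The series
$u\{\xi\}=\sum_{n}u\langle n\rangle\xi^{-n}$ maps $N$ to $N((\xi))$, we have
$\one\{\xi\}=1$, and for $u,v\in V$ and large $m$,
\begin{align}
(\xi_{1}-\xi_{2})^{m}[u\{\xi_{1}\},v\{\xi_{2}\}]&=0,\label{loc}\\
\big((\xi_{1}-\xi)^{m}u\{\xi_{1}\}v\{\xi\}\big)
\big|_{\xi_{1}=\xi e^{\lambda y}}
&=\xi^{m}(e^{\lambda y}-1)^{m}(Y[u,y]v)\{\xi\}.\label{ass}
\end{align}
The $\lambda$-modules killed by $\ep$ are just the $\Z$-graded $V$-modules,
with $u\{z\}=Y(z^{\dd}u,z)$.

\begin{prop}\label{deform}
Assume (R). Then $V\otimes\Bbbk$ has a $\lambda$-module structure which
reduces modulo $\ep$ to the $V$-module $V$.
\end{prop}
\pf
By (R), it is enough to lift an irreducible module $M$ as in Proposition
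\ref{lift}. We build the lift from correlation functions, as in \cite{Z}.

Let $s(y)=\phi(Y[u,y]v)$. Replacing $u$ by $(T+\dd)^{j}u$, we get
$\res_{y}f^{(j)}(\lambda y)s(y)=0$ for all $j\ge 0$. By the residue
theorem, polynomials in $(e^{\lambda y}-1)^{-1}$ satisfy these equations.
No nonzero element of $y\Bbbk[[y]]$ does. So $s(y)$ is a polynomial in
$(e^{\lambda y}-1)^{-1}$. Taking $v=\one$ gives $\phi\circ(T+\dd)=0$.

Let $u^{1},\dots,u^{n}\in V$, let $m_{ij}$ be even orders of locality,
and put $\xi_{i}=e^{\lambda y_{i}}$. The series
\[
\prod_{i<j}(\xi_{i}-\xi_{j})^{m_{ij}}\,
\phi(Y[u^{1},y_{1}]\cdots Y[u^{n},y_{n}]\one)
\]
lies in $\Bbbk[[y_{1},\dots,y_{n}]]$ and is symmetric in the pairs
$(u^{i},y_{i})$. By the previous paragraph, it is a polynomial in
$\xi_{1}$ of degree at most $\sum_{j}m_{1j}$. By symmetry it is a
polynomial in all the $\xi_{i}$. Dividing by
$\prod(\xi_{i}-\xi_{j})^{m_{ij}}$, we obtain a symmetric rational function
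$R(u^{1},\xi_{1};\dots;u^{n},\xi_{n})$. It is homogeneous of degree $0$,
since $\phi\circ(T+\dd)=0$. Associativity for $Y[\cdot,y]$ gives
\begin{equation}\label{ope}
R(\dots;u,\xi e^{\lambda y};v,\xi;\dots)=R(\dots;Y[u,y]v,\xi;\dots).
\end{equation}

Let $\mathcal{T}$ be the tensor algebra over $\Bbbk$ on symbols
$u\langle n\rangle$ linear in $u$. Define $\Phi:\mathcal{T}\to\Bbbk$ by
letting $\Phi(u^{1}\{\xi_{1}\}\cdots u^{n}\{\xi_{n}\})$ be the expansion of
$R$ in $|\xi_{1}|>\cdots>|\xi_{n}|$, and put
\[
N=\mathcal{T}/\{x\mid\Phi(\mathcal{T}x)=0\}.
\]
This module is graded, and it satisfies $\one\{\xi\}=1$ and (\ref{loc}).
The class of $1$ is killed by $u\langle n\rangle$ for $n>0$. If all the
$u\{\xi\}w$ are lower truncated, then (\ref{loc}) shows that so are all
the $u\{\xi\}v\langle n\rangle w$. Thus $u\{\xi\}N\subset N((\xi))$. Now
(\ref{ope}) gives (\ref{ass}), and $N$ is a $\lambda$-module.

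Modulo $\ep$, $\Phi(x)$ is the trace on $M(0)$ of the degree zero part of
$x$. So $\ep N$ is a nonzero quotient of the submodule of
$\operatorname{Hom}(M(0),M)$ generated by the inclusion map. It is
therefore a direct sum of copies of $M$. By Lemma \ref{cyclic} and (R),
$N/\ep N$ is completely reducible. Choose an irreducible summand $M_{1}$
on which the surjection $\ep:N/\ep N\to\ep N$ is nonzero, and a graded
submodule $K$ of $\ep N$ complementary to $\ep M_{1}$. The inverse image of
$M_{1}$ in $N/K$ is a $\lambda$-module which is free over $\Bbbk$ and lifts
$M$.
\epfv

\begin{thm}\label{inner}
Let $V$ be a simple graded vertex algebra satisfying (R) and (C). Then
there is $\omega\in V_{(2)}$ with $\omega_{0}=T$ and $\omega_{1}=\dd$.
\end{thm}
\pf
In the $\lambda$-module of Proposition \ref{deform}, substitute
$\xi=z^{\lambda}=z(1+\ep\log z)$ and write
$(z^{-\dd}u)\{z^{\lambda}\}=Y(u,z)+\ep c(u,z)$. Then
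\begin{equation}\label{cocycle}
c(u,z)=c_{0}(u,z)+[\dd,Y(u,z)]\log z,
\end{equation}
where $c_{0}(u,z)$ maps $V$ to $V((z))$. Since $(z_{1}-z_{2})^{2}$ is a
multiple of $z_{1}^{\lambda}-z_{2}^{\lambda}$, the identities (\ref{loc})
and (\ref{ass}) show that $\tilde{Y}=Y+\ep c$ satisfies, for large $m$,
\begin{align*}
(z_{1}-z_{2})^{m}[\tilde{Y}(u,z_{1}),\tilde{Y}(v,z_{2})]&=0,\\
\big((z_{1}-z)^{m}\tilde{Y}(u,z_{1})\tilde{Y}(v,z)\big)
\big|_{z_{1}=z+z_{0}}&=z_{0}^{m}\tilde{Y}(Y(u,z_{0})v,z).
\end{align*}
These are linear conditions on $c$. They are preserved by the operation
$\delta c=[T,c]-\partial_{z}c$, because the derivation
$[T,\cdot]-\partial_{z_{1}}-\partial_{z_{2}}$ kills $Y(u,z_{1})$,
$Y(v,z_{2})$ and $z_{1}-z_{2}$.

We have $\delta[\dd,Y]=-[T,Y]$ and $\delta^{2}[\dd,Y]=0$. So $\delta^{2}c$
contains no logarithm, and $Y+\ep\delta^{2}c$ makes $V\oplus\ep V$ a
$V$-module. It is graded if $\ep V_{(n)}$ is given degree $n-2$. By (R)
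this extension of $V$ by $\ep V$ splits. That is,
$\delta^{2}c(u,z)=[X,Y(u,z)]$ for an operator $X$ of degree $2$.

Put $\omega=X\one$ and $F(z)=e^{-zT}c(u,z)\one$. By skew-symmetry,
\[
F''(z)=e^{-zT}\delta^{2}c(u,z)\one=e^{-zT}Xe^{zT}u-Y(\omega,-z)u.
\]
The coefficients of $z^{-1}$ and $z^{-2}$ here are $\omega_{0}u$ and
$-\omega_{1}u$. On the other hand, by (\ref{cocycle}), $F(z)$ is the sum of
$(\dd u+zTu)\log z$ and a Laurent series. The second derivative of a
Laurent series has no terms in $z^{-1}$ or $z^{-2}$. So the same
coefficients are $Tu$ and $-\dd u$.
\epfv

When $V$ has negative weights or $\dim V_{(0)}>1$, this does not yet give
the Virasoro relations. We now use the filtrations of \cite{DGRZ}.
Condition (R) is not needed for this.

By (C), there is a homomorphism from the commutative algebra $V/C_{2}(V)$
onto $\C$. Let $p:V\to\C$ be the corresponding functional. Then
$p\circ T=0$, and
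\[
p(Y(u,z)v)=p(Y(v,-z)u)\in p(u)p(v)+z^{-1}\C[z^{-1}].
\]
For $r\in\N$, put
\[
E_{r}=\{u\in V\mid p(Y(u,z)v)\in z^{-r}\C[z^{-1}]\mbox{ for all }v\in V\}.
\]
Thus $E_{0}=V$ and $E_{1}=\ker p$. The iterate formula gives
$C_{r}(V)\subset E_{r}$ for $r\ge 2$, so $E_{r}$ has finite codimension.
By locality and the iterate formula, $\bigcap E_{r}$ is an ideal, so it is
zero.

Suppose that an operator $D$ satisfies
$[D,Y(u,z)]=Y(Du,z)+z\partial_{z}Y(u,z)$. Examples are $\dd$, and
$\omega_{1}$ for any $\omega$ with $\omega_{0}=T$. Then $D$ induces a
derivation of $V/C_{2}(V)$. A derivation of a finite-dimensional
commutative $\C$-algebra takes nilpotent values. Hence
\begin{equation}\label{stable}
p\circ D=0,\qquad\mbox{and so}\qquad DE_{r}\subset E_{r}.
\end{equation}
In particular, the $E_{r}$ are graded, and $E_{r}\cap V_{(n)}=0$ when $r$
is large relative to $n$.

For $s\in\frac12\Z$, let $\G^{s}$ be the span of the vectors
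\[
u^{1}_{n_{1}}\cdots u^{k}_{n_{k}}\one,\qquad u^{i}\in E_{r_{i}},\quad
\sum_{i}\left(\frac{r_{i}}{2}-n_{i}-1\right)\ge s.
\]
By definition, $u_{n}\G^{s}\subset\G^{s+r/2-n-1}$ for $u\in E_{r}$.

\begin{lemma}[cf.\ \cite{DGRZ}, Lemmas 3.2 and 3.3]\label{degree}
We have $p(\G^{1/2})=0$.
\end{lemma}
\pf
Let $u^{i}\in E_{r_{i}}$ and $F=p(Y(u^{1},z_{1})\cdots Y(u^{k},z_{k})\one)$.
For large $m$, locality shows that $F\prod_{i<j}(z_{i}-z_{j})^{m}$ is a
polynomial of degree at most $d_{i}=m(k-1)-r_{i}$ in $z_{i}$. It is killed
by $\sum\partial_{z_{i}}$. The polynomials with these degree bounds form a
finite-dimensional $\mathfrak{sl}_{2}$-module, with lowering operator
$\sum\partial_{z_{i}}$, in which total degree $d$ has weight
$2d-\sum d_{i}$. Lowest weights are nonpositive. Hence every monomial
$\prod z_{i}^{-n_{i}-1}$ occurring in $F$ has total degree at most
$-\sum r_{i}/2$.
\epfv

\begin{lemma}[cf.\ \cite{DGRZ}, Lemma 3.4]\label{radical}
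For $r\ge 1$, the space $K_{r}=\{u\in E_{r}\mid p(u_{r-1}E_{r})=0\}$ equals
$E_{r+1}+TE_{r-1}$.
\end{lemma}
\pf
This is clear for $r=1$, so let $r\ge 2$. The inclusion
$E_{r+1}+TE_{r-1}\subset K_{r}$ is immediate. The map
$u\mapsto p\circ u_{r-1}$ embeds $K_{r}/E_{r+1}$ in the dual of
$E_{1}/(E_{r}+TE_{1})$. For every $s\ge 2$, $T$ induces an injection
$E_{1}/E_{s-1}\to E_{1}/E_{s}$. Taking $s=r$, we get
$\dim K_{r}/E_{r+1}\le\dim E_{r-1}/E_{r}$. Taking $s=r+1$, we see that the
right side is the dimension of $(E_{r+1}+TE_{r-1})/E_{r+1}$.
\epfv

\begin{thm}\label{regrade}
Let $V$ be a simple graded vertex algebra satisfying (C), and suppose that
$T=\omega_{0}$ for some $\omega\in V$. Then $V$ has a conformal vector
$\nu\in V_{(2)}$ such that the eigenspaces $V^{h}$ of $\nu_{1}$ are finite
dimensional and
\[
V=\coprod_{h\in\frac12\N}V^{h},\qquad V^{0}=\C\one,\qquad \nu_{2}V^{1}=0.
\]
If moreover $\omega_{1}=\dd$, then there is $\alpha\in V^{1}$ such that
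$\nu+T\alpha$ is a conformal vector with $L(0)=\dd$. Both conclusions hold
if $V$ satisfies (R), and both hold if $V$ is a vertex operator algebra.
\end{thm}
\pf
We may replace $\omega$ by its component in $V_{(2)}$. By (\ref{stable}),
$p(\omega)=0$ and $p\circ\omega_{1}=0$. So $\omega\in E_{3}$.

We first show that $\omega\in K_{3}$. Let $v\in E_{3}$ and
$\kappa=p(\omega_{2}v)$. We have
\[
[\omega_{-1},v_{2}]=-v_{0}-(\omega_{1}v)_{0}+(\omega_{2}v)_{-1}
+\sum_{j\ge 3}(-1)^{j}(\omega_{j}v)_{1-j}.
\]
Here $v,\omega_{1}v\in E_{3}$ and $\omega_{2}v-\kappa\one\in E_{1}$. So
$[\omega_{-1},v_{2}]-\kappa$ maps $\G^{s}$ to $\G^{s+1/2}$. Since
$\omega_{-1}\G^{s}\subset\G^{s+3/2}$, $v_{2}\G^{s}\subset\G^{s-3/2}$ and
$v_{2}\one=0$, induction gives
\[
(v_{2})^{k}(\omega_{-1})^{k}\one\equiv k!\,(-\kappa)^{k}\one
\pmod{\G^{1/2}}.
\]
But $(\omega_{-1})^{k}\one$ has weight $2k$. By Lemma \ref{span}, for large
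$k$ it is a combination of vectors (\ref{mono}) with $d>3k/2$, and such a
vector lies in $\G^{d}$. So the left side is in $\G^{1/2}$, and Lemma
\ref{degree} gives $\kappa=0$.

By Lemma \ref{radical}, there is $b\in V_{(1)}$ with
$\nu=\omega-Tb\in E_{4}$. Then $\nu_{0}=T$ and $p\circ\nu_{2}=0$. Put
$H=\nu_{1}$. For $r\ge 1$ and $u,v\in E_{r}$, take the coefficient of
$z^{1-r}$ in
\[
0=p(\nu_{2}Y(u,z)v)=p(Y(u,z)\nu_{2}v)+p(Y((\nu_{2}+2zH+z^{2}T)u,z)v).
\]
The result is $2p((Hu)_{r-1}v)=r\,p(u_{r-1}v)$. By (\ref{stable}) and Lemma
\ref{radical},
\begin{equation}\label{H}
(H-r/2)E_{r}\subset E_{r+1}+TE_{r-1}.
\end{equation}

The operator $H$ preserves each $V_{(n)}$, so it is locally finite. Also
$[H,T]=T$. Let $E_{r}^{h}$ be the generalized $h$-eigenspace of $H$ in
$E_{r}$. As $TE_{0}=TE_{1}$, we read $E_{0}$ as $E_{1}$ in this paragraph.
By (\ref{H}),
\begin{equation}\label{push}
E_{r}^{h}\subset E_{r+1}^{h}+TE_{r-1}^{h-1}\qquad\mbox{if }r\ne 2h.
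\end{equation}
Suppose that $2h\notin r+\N$. Iterating (\ref{push}) inside each $V_{(n)}$
gives $E_{r}^{h}\subset TE_{r-1}^{h-1}$. The pair $(h-1,r-1)$ satisfies the
same assumption, so $E_{r}^{h}\subset\bigcap_{k}T^{k}V=0$. Thus the
eigenvalues $h$ of $H$ on $E_{1}$ are positive elements of $\frac12\Z$.
Moreover $E_{2h+1}^{h}=0$, so $E_{1}^{h}$ is finite dimensional. Now
(\ref{H}) gives $(H-h)E_{2h}^{h}=0$, and (\ref{push}) gives
$E_{1}^{h}=E_{2h}^{h}+TE_{1}^{h-1}$. By induction on $h$, $H$ is
diagonalizable. Its kernel is $\C\one$.

The eigenspaces $V^{h}$ grade the vertex algebra $V$. Replace $\nu$ by its
component in $V^{2}$. This changes neither $\nu_{0}$ nor $\nu_{1}$, and
$\nu$ stays in $E_{4}\cap V_{(2)}$. Now $\nu_{3}\nu\in\C\one$ and
$\nu_{n}\nu=0$ for $n\ge 4$, and skew-symmetry gives $\nu_{2}\nu=0$. So $\nu$
is a conformal vector. Also $\nu_{2}V^{1}\subset\C\one\cap\ker p=0$.

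If $\omega_{1}=\dd$, then $b_{0}=H-\dd$ commutes with $H$. So
$b_{0}=\alpha_{0}$, where $\alpha$ is the component of $b$ in $V^{1}$. The
vector $\alpha$ is primary, $\alpha_{0}\alpha=0$ and
$\alpha_{1}\alpha\in\C\one$. Hence $\nu+T\alpha$ is a conformal vector (see
\cite{DM}), with $L(0)=H-\alpha_{0}=\dd$. The case of (R) follows from
Theorem \ref{inner}.
\epfv

Some hypothesis beyond (C) is necessary:

\begin{prop}
There is a simple $\N$-graded vertex algebra satisfying (C), with
$V_{(0)}=\C\one$, which has no conformal vector.
\end{prop}
\pf
Take the Fock space of one odd generalized free field $\psi$ of weight
$3/2$, with $\psi(z_{1})\psi(z_{2})\sim(z_{1}-z_{2})^{-3}$. It is irreducible
under the modes of $\psi$, so its even part $V$ is simple. Since
$V_{(2)}=0$, the operator $T$ is not of the form $\omega_{0}$.

Let $\mu\in V_{(N)}^{*}$ vanish on $C_{2}(V)$. The polynomial
\[
\prod_{i<j}(z_{i}-z_{j})^{3}\,\mu(\psi(z_{1})\cdots\psi(z_{4})\one)
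\]
is symmetric, translation invariant and homogeneous of degree $N+12$. As
$\mu(Y(u,s)v)\in\C[s^{-1}]$ for $u,v\in V$, its degree in each of the
directions $(1,1,0,0)$, $(1,0,1,0)$ and $(1,0,0,1)$ is at most $12$. These
and $(1,1,1,1)$ form a basis, so the polynomial vanishes if $N>24$. Setting
$z_{3}=z_{4}$, we conclude that the bilinears
$u=\psi_{-i}\psi_{-j}\one$ of weight greater than $24$ lie in $C_{2}(V)$.

By Wick's theorem, the bilinears generate $V/C_{2}(V)$, and $u_{-1}u$ is a
combination of bilinears of weight $2\wt u$. By descending induction they
are all nilpotent. So (C) holds.
\epfv

\section{Rigidity and the Verlinde conjecture}

From now on $V$ satisfies (R) and (C). We fix any conformal vector $\omega$
with $L(0)=\dd$; one exists by Theorem \ref{regrade}. Then $V$ is a
vertex operator algebra, possibly with negative weights, and
``module'' will have its usual meaning. Let $W^{a}$, $a\in\A$, be the
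irreducible modules, with $W^{e}=V$ and lowest weights $h_{a}$. Let
$N_{a_{1}a_{2}}^{a_{3}}$ be the fusion rules.

Let $\U=\exp(\sum_{j>0}c_{j}L(j))$ be the operator of the change of
coordinate $e^{y}-1$, so that
$\U\Y(w,y)\U^{-1}=\Y(e^{yL(0)}\U w,e^{y}-1)$ for every intertwining operator
$\Y$ (see \cite{H1}). For a module $M$, put
\[
Z_{M}(u,\tau)=\tr_{M}o(\U u)q^{L(0)-\frac{c}{24}},\qquad Z_{a}=Z_{W^{a}}.
\]
We use three known results. None of them restricts the weights of $V$ or
requires $V'\cong V$.

\begin{enumerate}
\item (\cite{Z}, \cite{DLM}.) The $h_{a}$ are rational. The $Z_{a}$ converge
on the upper half plane and are linearly independent. There is an
invertible matrix $S$ such that
\begin{equation}\label{S}
Z_{a}(\tau^{-L(0)}u,-1/\tau)=\sum_{b\in\A}S_{a}^{b}Z_{b}(u,\tau).
\end{equation}

\item (\cite{HLZ}, \cite{H4}.) For any vertex operator algebra, products and
iterates of intertwining operators among $C_{1}$-cofinite modules converge
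and satisfy associativity, and give a braided monoidal category with product
$\boxtimes$. By Lemma \ref{cyclic}, all our modules are $C_{1}$-cofinite. We
write $\Y_{\boxtimes}$ for the universal intertwining operators.

\item (\cite{EP}, Theorem 1.1.) In a semisimple braided monoidal category
with simple unit and finite-dimensional morphism spaces, a simple object
$W$ is rigid if the unit is a summand of some $W\boxtimes X$ and
$\dim\operatorname{End}(W^{\boxtimes n})<n!$ for some $n$.
\end{enumerate}

\begin{prop}\label{rigid}
The category of $V$-modules is rigid.
\end{prop}
\pf
Since $\A$ is finite, $\dim\operatorname{End}(W^{\boxtimes n})$ grows at most
exponentially. So for each irreducible $W$ we need only a nonzero
intertwining operator of some type $\binom{V}{W\;X}$.

Let $\nu$ be as in Theorem \ref{regrade}. The operators $\omega_{1}$ and
$\nu_{1}$ commute on every weak module. If one of them is diagonalizable with
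finite-dimensional eigenspaces on an irreducible weak module, then the other
is locally finite. Its nilpotent part is an endomorphism, hence zero, and
Lemma \ref{cyclic} applies to the grading that it defines. So $(V,\omega)$ and
$(V,\nu)$ have the same irreducible modules.

They also have the same intertwining operators. Indeed, for $u=\omega-\nu$,
skew-symmetry gives $0=u_{0}\omega\in Tu+T^{2}V_{(1)}$. As
$\ker T\subset V_{(0)}$, we get $u\in TV$. So $\omega_{0}=\nu_{0}$ on all
modules.

Now form contragredients $W^{\vee}$ with respect to $\nu$. The constructions
in Sections 5.2--5.5 of \cite{FHL} apply to a $\frac12\N$-grading, with
$(-z^{-2})^{L(0)}$ read as $e^{\pi i\nu_{1}}z^{-2\nu_{1}}$. Since
$\nu_{2}V^{1}=0$, the projection $V\to V^{0}$ is a vector of $V^{\vee}$ killed
by $L(-1)$. Hence $V^{\vee}\cong V$, as in \cite{L1}. Applying skew-symmetry
and then adjunction to $Y_{W}$, we obtain a nonzero intertwining operator of
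type $\binom{V^{\vee}}{W\;W^{\vee}}$.
\epfv

\begin{thm}\label{main}
Let $V$ be a simple $\Z$-graded vertex algebra with the following properties:
\begin{enumerate}
\item[{\rm (R)}] Its $\N$-graded modules are completely reducible.
\item[{\rm (C)}] $0<\dim V/C_{2}(V)<\infty$.
\end{enumerate}
Then $V$, with its given grading, admits the structure of a vertex operator
algebra. For every such structure, $S_{e}^{b}\ne 0$ for all $b\in\A$, and
\begin{equation}\label{diag}
\sum_{a_{3}\in\A}N_{a_{1}a_{2}}^{a_{3}}S_{a_{3}}^{b}
=\frac{S_{a_{1}}^{b}}{S_{e}^{b}}\,S_{a_{2}}^{b}.
\end{equation}
Thus $S$ diagonalizes all the fusion matrices, and
\[
N_{a_{1}a_{2}}^{a_{3}}=\sum_{b\in\A}
\frac{S_{a_{1}}^{b}S_{a_{2}}^{b}(S^{-1})_{b}^{a_{3}}}{S_{e}^{b}}.
\]
\end{thm}
\pf
The first assertion is in Theorem \ref{regrade}. For the rest we adapt the
argument of \cite{MS}, \cite{H2} and \cite{M1}. Let $W=W^{a_{1}}$, with dual
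$W^{*}$ and maps $\ev:W^{*}\boxtimes W\to V$ and
$\coev:V\to W\boxtimes W^{*}$. For homogeneous $w^{*}\in W^{*}$ and $w\in W$,
consider the formal series in $y$
\[
G_{a}(w^{*},w;y,\tau)=Z_{a}(\ev\Y_{\boxtimes}(w^{*},y)w,\tau).
\]

{\it The differential equation} (cf.\ \cite{H1}). By (\ref{ward}) and the
commutator formula,
\[
G_{a}(w^{*},\res_{x}\wp(x)Y(u,x)w)+G_{a}(\res_{x}\wp(y+x)Y(u,x)w^{*},w)=0.
\]
Skew-symmetry and $Z_{a}\circ T=0$ give the same identity with the two
arguments exchanged and $y$ replaced by $-y$. These relations are
homogeneous over the ring $\mathcal{R}=\C[g_{2},g_{3},\wp(y),\wp'(y)]$, whose
generators have weights $4,6,2,3$. Since $W$ and $W^{*}$ are
$C_{2}$-cofinite, the quotient of $\mathcal{R}\otimes W^{*}\otimes W$ by these
relations is a Noetherian module. Considering the elements
$L(-1)^{j}w^{*}\otimes w$, we find that all the $G_{a}(w^{*},w)$ are killed by
an operator
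\[
\partial_{y}^{m}+p_{1}\partial_{y}^{m-1}+\cdots+p_{m},\qquad
p_{j}\in\mathcal{R}\mbox{ of weight }j.
\]
Its singular points are the lattice points. They are regular, with
exponents independent of $q$, and the coefficients are holomorphic in $q$ for
$|q|<1$. Hence $G_{a}$ converges for small $y$ and continues along every path
avoiding the lattice. For solutions depending holomorphically on $q$, or on
a root of $q$, continuation along a fixed path and expansion at its end may
be computed on each Taylor coefficient in this parameter.

Let $\tau$ be purely imaginary and $\ell=-2\pi i\tau>0$. Let $\varpi$ be
$2\pi i$ or $\ell$, and continue $G_{a}$ along the segment from $0$ to $\varpi$.
Put $t=\varpi-y$, and give $y$ and $t$ the argument of $\varpi$, namely
$\pi/2$ or $0$. We claim that for small $t$,
\begin{equation}\label{end}
G_{a}(w^{*},w;\varpi-t,\tau)=\Lambda_{a}^{\varpi}(\Y_{\boxtimes}(w,t)w^{*},\tau),
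\end{equation}
where $\Lambda_{a}^{\varpi}(\cdot,\tau)$ is a functional on $W\boxtimes W^{*}$, and
that
\begin{equation}\label{loops}
\Lambda_{a}^{2\pi i}\circ\coev=\beta_{a}Z_{a},\qquad
\Lambda_{a}^{\ell}\circ\coev=Z_{W\boxtimes W^{a}}
\end{equation}
for some $\beta_{a}\in\C$. The functional in (\ref{end}) is unique, since the
coefficients of $\Y_{\boxtimes}$ span $W\boxtimes W^{*}$. To prove the claim, note
that the coefficients of $G_{a}$ in $q$ are the traces, on the weight spaces of
$W^{a}$, of the iterate
\begin{equation}\label{iter}
Y_{W^{a}}(\ev\Y_{\boxtimes}(e^{yL(0)}\U w^{*},e^{y}-1)\U w,1).
\end{equation}

{\it The period $2\pi i$.} Move the segment slightly into
$\operatorname{Re}y<0$. There, by skew-symmetry and associativity, (\ref{iter})
is a product
\begin{equation}\label{prod}
\Y'(\U w,1)\Y''(e^{yL(0)}\U w^{*},e^{y}).
\end{equation}
Adding $2\pi i$ to $y$ replaces $\Y''$ by another intertwining operator. So at
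$y=2\pi i-t$, after conjugation by $e^{tL(0)}$, associativity turns
(\ref{prod}) into
\begin{equation}\label{iter2}
\Y_{3}(\U\Y_{\boxtimes}(w,t)w^{*},1),
\end{equation}
with $\Y_{3}$ of type $\binom{W^{a}}{W\boxtimes W^{*}\;\,W^{a}}$. Thus (\ref{end})
holds with
$\Lambda_{a}^{2\pi i}=\tr\Y_{3}(\U\,\cdot\,,1)q^{L(0)-c/24}$. The operator
$\Y_{3}(\coev\,\cdot\,,z)$ has type $\binom{W^{a}}{V\;W^{a}}$, so it is a
multiple $\beta_{a}Y_{W^{a}}$.

{\it The period $\ell$.} Let $M=W\boxtimes W^{a}$, and let
$g:W^{*}\boxtimes M\to W^{a}$ be the map induced by $\ev$. Put
$\Y_{1}=g\circ\Y_{\boxtimes}$, and let $\Y_{2}$ be the universal intertwining
operator of type $\binom{M}{W\;W^{a}}$. For $y>0$, (\ref{iter}) continues to
\[
e^{yL(0)}\Y_{1}(\U w^{*},1)e^{-yL(0)}\Y_{2}(\U w,1).
\]
Writing $P_{n}$ for the projection to weight $n$, we get
\begin{equation}\label{double}
q^{c/24}G_{a}=\sum_{m}\sum_{n}e^{-mt}e^{-ny}
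\tr\big(P_{m}\Y_{1}(\U w^{*},1)P_{n}\Y_{2}(\U w,1)P_{m}\big).
\end{equation}
The differential equation has no singularity for $|q|<|e^{-y}|<1$. So
$e^{h_{a}t}$ times the left side is holomorphic in $(y,e^{-t})$ for
$\operatorname{Re}y>0$ and $|e^{-t}|<1$. The weights $n$ have a common
denominator $D$, so this function has period $2\pi iD$ in $y$. The right side
gives its Laurent expansion in $e^{-y/D}$ and $e^{-t}$. Hence (\ref{double})
converges absolutely.

We may therefore sum over $m$ first. By the cyclicity of the trace,
\[
G_{a}=\tr_{M}\Y_{2}(e^{tL(0)}\U w,e^{t})\Y_{1}(\U w^{*},1)q^{L(0)-c/24}.
\]
For small $t$, this product has the form (\ref{iter2}), where $\Y_{3}$ now
corresponds to the map
\[
(W\boxtimes W^{*})\boxtimes M\longrightarrow W\boxtimes(W^{*}\boxtimes M)
\stackrel{1\boxtimes g}{\longrightarrow}M.
\]
The rigidity axiom says that $\Y_{3}(\coev\,\cdot\,,z)=Y_{M}$. This completes
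the proof of (\ref{end}) and (\ref{loops}).

{\it Comparison.} By (\ref{S}) and $L(0)$-conjugation, with
$\arg\tau=\pi/2$,
\[
\sum_{b}S_{a}^{b}G_{b}(w^{*},w;y,\tau)
=G_{a}(\tau^{-L(0)}w^{*},\tau^{-L(0)}w;y/\tau,-1/\tau).
\]
As $y$ runs from $0$ to $2\pi i$, $y/\tau$ runs from $0$ to $2\pi i/\tau$, which
is the period $\ell$ belonging to $-1/\tau$. So (\ref{end}) and (\ref{loops})
give
\[
\sum_{b}S_{a}^{b}\beta_{b}Z_{b}(u,\tau)
=Z_{W\boxtimes W^{a}}(\tau^{-L(0)}u,-1/\tau).
\]
By linear independence,
$S_{a}^{b}\beta_{b}=\sum_{a_{3}}N_{a_{1}a}^{a_{3}}S_{a_{3}}^{b}$. For $a=e$ this
reads
\begin{equation}\label{row}
S_{a_{1}}^{b}=\beta_{b}S_{e}^{b}.
\end{equation}
If $S_{e}^{b}$ were zero, then a whole column of $S$ would vanish, since $a_{1}$
is arbitrary. So $S_{e}^{b}\ne 0$, and (\ref{diag}) follows.
\epfv

\section{Nondegeneracy and modular tensor categories}

A semisimple braided tensor category is {\it nondegenerate} if the unit is
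the only simple object whose double braiding with every object is trivial.
A ribbon fusion category is modular if and only if it is nondegenerate; see
\cite{EGNO}, Section 8.20.

\begin{thm}\label{modular}
Let $V$ be a simple $\Z$-graded vertex algebra satisfying (R) and (C). Then
the $V$-modules form a nondegenerate braided fusion category. If $V'\cong V$,
it is a modular tensor category with twist $e^{2\pi iL(0)}$.
\end{thm}
\pf
Rigidity is Proposition \ref{rigid}. We keep the notation of the last proof,
and suppose that $W^{*}$ has trivial double braiding with every module. Then
$\Y''$ in (\ref{prod}) involves only integral powers of its variable. So, in
$\operatorname{Re}y<0$, adding $2\pi i$ to $y$ multiplies $G_{a}$ by the scalar by
which $e^{2\pi iL(0)}$ acts on $W^{*}$. By skew-symmetry,
$\Lambda_{a}^{2\pi i}=Z_{a}\circ g'$ for a module map $g':W\boxtimes W^{*}\to V$
which does not depend on $a$. Thus $\beta_{a}$ does not depend on $a$. By
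(\ref{row}), the rows $a_{1}$ and $e$ of $S$ are proportional. Hence
$W\cong V$ and $W^{*}\cong V$.

If $V'\cong V$, then the dual of an irreducible module is its contragredient,
which has the same weights. So $e^{2\pi iL(0)}$ is a ribbon twist.
\epfv

\begin{rema}
{\rm If the grading by $\nu_{1}$ in Theorem \ref{regrade} is integral, then
$(V,\nu)$ satisfies all three hypotheses of Theorem 2.1 of \cite{H0}. In that
case the category is modular whether or not $V$ is self-contragredient for
its original grading. In the remaining case, where $V'\not\cong V$ and
half-integral weights occur, we make no claim about a ribbon structure.}
\end{rema}

\end{document}
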